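\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{summary}{Theorem (Summary)}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ini}{\mathrm{in}}

\begin{document}

\title{Global stability and inviscid damping of 3D Couette flow\\ in ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Couette flow $(y,0,0)^T$ in a homogeneous magnetic field $\alpha(\sigma,0,1)^T$ on $\T\times\R\times\R$, for the 3D incompressible MHD equations with no viscosity and no resistivity. For every $\alpha\neq0$ and $\sigma\in\R$ we prove that this equilibrium is nonlinearly asymptotically stable to small, localized perturbations that are analytic in $(x,z)$, Gevrey-2 in $y$, and keep the magnetic surfaces intact. The last condition is automatic if only the velocity is perturbed. The solution is global, stays small in $L^2\cap L^\infty$, and scatters to two Alfv\'en waves. The $x$-dependent parts of the velocity and magnetic field normal to the mean magnetic surfaces decay like $\jap{t}^{-1}$, while gradients typically grow like $t$. The condition on the magnetic field is sharp: a small, localized analytic perturbation is stable in our sense if and only if every field line has the same height at its two ends. Earlier results for this equilibrium, set on $\T\times\R\times\T$, require data that vanish with the viscosity. To our knowledge this is the first proof of nonlinear inviscid damping near a shear flow in a three-dimensional fluid without dissipation.
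\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{Problem statement and background}
We study the ideal incompressible MHD equations
\begin{equation}\label{eq:mhd}
\begin{cases}
\p_t\tilde u+\tilde u\cdot\nabla\tilde u-\tilde b\cdot\nabla\tilde b=-\nabla\tilde p,\\
\p_t\tilde b+\tilde u\cdot\nabla\tilde b-\tilde b\cdot\nabla\tilde u=0,\\
\nabla\cdot\tilde u=\nabla\cdot\tilde b=0
\end{cases}
\end{equation}
for $(x,y,z)\in\T\times\R\times\R$, where $\T=\R/2\pi\Z$. The pair
\[
u_s=(y,0,0)^T,\qquad b_s=\alpha(\sigma,0,1)^T
\]
is a steady state. We write $\tilde u=u_s+u$ and $\tilde b=b_s+b$, and denote the initial perturbation by $(u_\ini,b_\ini)$. Since \eqref{eq:mhd} is invariant under $\tilde b\mapsto-\tilde b$, we take $\alpha>0$.

Without a magnetic field, inviscid 3D Couette flow is unstable already at the linear level. The lift-up effect \cite{EP} makes the streamwise velocity grow linearly in time. A viscosity $\nu$ eventually stops this growth, and one then asks for the \emph{transition threshold}, the least $\gamma$ such that perturbations of size $\ll\nu^\gamma$ are stable. Liss \cite{Liss} showed that a spanwise magnetic field turns the lift-up growth into an oscillation. With this obstruction gone, it is no longer clear that dissipation is needed at all.
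\begin{equation}\tag{Q}\label{eq:Q}
\parbox{0.84\linewidth}{\emph{Can a magnetic field make 3D Couette flow nonlinearly asymptotically stable at infinite fluid and magnetic Reynolds numbers? If so, for which perturbations?}}
\end{equation}
We answer \eqref{eq:Q} when the spanwise direction is unbounded.

\subsection{Previous work}
For the Navier--Stokes equations on $\T\times\R\times\T$, Bedrossian, Germain and Masmoudi proved $\gamma\le1$ for Gevrey data \cite{BGMG} and $\gamma\le3/2$ for Sobolev data \cite{BGMS}. Wei and Zhang \cite{WZ21} obtained $\gamma\le1$ in $H^2$.

Our starting point is \cite{Liss}, which treats MHD on the same domain with viscosity and resistivity equal to $\nu$. It gives $\gamma\le1$ in high Sobolev regularity, together with $\jap t^{-1}$ inviscid damping, when $\alpha$ is large and $\sigma$ is Diophantine. Liss expected that $\gamma<1$ for Gevrey data. He also pointed out that only counterpropagating Alfv\'en waves interact, and left open how to exploit this \cite[Sec.~1.4 and Remark~4.1]{Liss}. Unequal diffusivities were later treated in \cite{RZZ}, and rational $\sigma$ in \cite{WXZ}. For $\sigma=0$, Knobel \cite{Kn3} reached data of size $\nu^{5/6}$ by allowing nonlinear transient growth. All of these results use enhanced dissipation and give no information at $\nu=0$.

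Nonlinear inviscid damping of shear flows has so far been a two-dimensional theory. For the Euler equations it was proved near Couette flow by Bedrossian and Masmoudi \cite{BM}, and extended in \cite{IJ1,IJ2,MZ}. The role of Gevrey-2 regularity is explained in \cite{DM}. For 2D MHD near Couette flow in a parallel field, Zhao and Zi \cite{ZZ} proved global stability without viscosity but with resistivity. In the ideal 2D case, Knobel \cite{Kn2} proved that Gevrey perturbations of size $\epsilon$ remain stable up to times of order $\epsilon^{-1}$, and that vorticity and current grow linearly. This is the closest earlier result without dissipation.

When there is no shear, Bardos, Sulem and Sulem \cite{BSS} used the separation of Alfv\'en waves to construct global ideal solutions near a homogeneous field; see also \cite{HXY,CL,WZ17}. In those works the gradient of the solution stays small, which is false in our problem. Global 3D Euler solutions near a rigid rotation were constructed in \cite{GPW} under axial symmetry.

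\subsection{Summary of main result}
If $b_\ini$ is small and localized, each line of the field $b_s+b_\ini$ runs from $z=-\infty$ to $z=+\infty$ and has limiting heights $y_-$ and $y_+$. Our results, stated in full in Sec.~\ref{sec:results}, include the following.

\begin{summary}
Let $\alpha\ne0$ and $\sigma\in\R$, and let $(u_\ini,b_\ini)$ be small, localized and analytic. If $y_+=y_-$ on every field line, in particular if $b_\ini=0$, then the solution of \eqref{eq:mhd} is global, remains close to $(u_s,b_s)$, converges to it locally uniformly, and undergoes inviscid damping. Otherwise the solution cannot be both global and uniformly small with $b$ bounded in $L^1_zL^\infty_{x,y}$.
\end{summary}

\subsection{Brief discussion of results and ideas of the proof}
The field need not be strong, and there is no arithmetic condition on $\sigma$ and no symmetry assumption. The main difficulty is that the Alfv\'en waves do not decay while the Couette flow mixes them. Their gradients have size $\epsilon t$, so the perturbation eventually carries more shear than the background. The proof has three ingredients.

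First, we use the label $Y$ of the magnetic surfaces as the vertical coordinate and keep $x,z$ Eulerian. Such semi-Lagrangian coordinates are classical for long waves and hydrostatic flows \cite{Zak,Bre}. Unlike the coordinates in \cite{BM,BGMS}, they depend on the $x$-dependent modes. Both Els\"asser fields transport $Y$, so there is no advection in $Y$ at all. We find unknowns for which the problem becomes the \emph{linearized} system with a quadratic forcing. This forcing never differentiates a wave in the mixing direction, and it contains no explicit factor of $t$.

Second, we must show that the coordinates do not degenerate. This requires the $x$-dependent displacement of the surfaces to be $O(\epsilon/t)$, with no loss. The tension of the field lines gives exactly this rate in $L^\infty_z$, but not in $L^2_z$ (see Sec.~\ref{sec:linear}). We therefore estimate pointwise in $z$ and on the Fourier side in the other variables.

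Third, we construct a single majorant $M$ for all unknowns. Its growth rates along the two families of characteristics are bounded below by multiples of two weights $E_+$ and $E_-$. We bound the two waves by $E_\pm M$ and the pressure gradient by $E_+E_-M$. Integration along a characteristic then removes exactly the extra factor. One part of $M$ is a radius of analyticity that drops across each wave front. It combines Cauchy's majorants with Alinhac's ghost weight \cite{Ali} and the spatial weights of \cite{BSS}. Another part handles the Orr critical times and is a simplified relative of the weight in \cite{BM}.

We treat only the ideal equations. Resistivity destroys the magnetic surfaces, and we do not claim estimates uniform in $\nu>0$. The assumption $z\in\R$ is essential to the method. We do not know whether analyticity in $(x,z)$ can be relaxed to Gevrey regularity.

\subsection{Notations and conventions}
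We write $\jap a=\sqrt{1+a^2}$. Components of velocities and fields carry superscripts, and components of gradients carry subscripts. \emph{The indices $i,j$ range over $\{1,3\}$ only} and are summed when repeated. For functions of $(t,X,Y,z)$ we set $\p_1=\p_X$, $\p_3=\p_z$ and
\[
\p_Y^L=\p_Y-t\p_X,\quad \nabla_L=(\p_X,\p_Y^L,\p_z),\quad \Delta_L=\nabla_L\cdot\nabla_L,\quad
\p_\sigma=\sigma\p_X+\p_z,\quad \p_\pm=\p_t\pm\alpha\p_\sigma .
\]
A derivative $\p^\beta$ is always taken in $(X,Y,z)$. The average of $F$ in its periodic variable is $F_0$, and $F_{\neq}=F-F_0$. Outside Sec.~\ref{sec:linear}, the Fourier transform acts only in the first two variables:
\[
\hat F(k,\eta,z)=\frac1{4\pi^2}\int_{\T\times\R}e^{-\mathrm i(kX+\eta Y)}F(X,Y,z)\,dX\,dY .
\]
Implicit constants may depend on the parameters $\alpha,\delta,r$ of Theorem~\ref{thm:main}. In Secs.~\ref{sec:outline}--\ref{sec:nonlin} there is also a large parameter $L$, and dependence on it is always shown by writing $\les_L$ or $\approx_L$.

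\section{Linear effects}\label{sec:linear}
This section motivates the unknowns and the norm. It is not used in the proofs.

Linearize \eqref{eq:mhd} and let $U,B,P$ be the perturbations in the coordinates $X=x-ty$, $Y=y$. Suppose that the magnetic surfaces have a vertical displacement $\chi$, so that $U^2=\p_t\chi$ and $B^2=\alpha\p_\sigma\chi$. Then $W^\pm=U\pm B+\chi e_1$ satisfies
\begin{equation}\label{eq:linearized}
\p_\mp W^\pm+\nabla_LP=0,\qquad \p_\pm\chi=W^{\pm,2},\qquad \nabla_L\cdot W^\pm=\p_X\chi .
\end{equation}
Displacement variables go back to Frieman and Rotenberg \cite{FR}. A related correction of the velocity was used for 2D Couette flow in \cite{Kn1}.

\subsection{Lift-up effect}
The pressure solves $\Delta_LP=-2\p_X\p_t\chi$, so $W_0^\pm$ are free waves and $\chi_0$ solves the wave equation in $(t,z)$. For data localized in $z$, d'Alembert's formula shows that $\chi_0$ stays bounded. The lift-up effect contributes only the bounded term $-\chi_0$ to $U_0^1$.

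\subsection{Inviscid damping}
Let $l$ be the frequency in $z$ and $p=k^2+(\eta-kt)^2+l^2$. By \eqref{eq:linearized}, $\phi=p^{1/2}\hat\chi$ solves
\[
\p_t^2\phi+\Big(\alpha^2(\sigma k+l)^2-\frac{k^2(k^2+l^2)}{p^2}\Big)\phi=0 .
\]
Away from the critical time $t=\eta/k$ the potential is small, and $|\nabla_L|\chi$ behaves like a one-dimensional wave. Such a wave is bounded but in general fills the region $|z|\le\alpha t$. So we expect $\chi_{\neq}$ to be of size $t^{-1}$ in $L^\infty_z$, and only $t^{-1/2}$ in $L^2_z$. The difference comes from the resonance $\sigma k+l=0$, which is present for every $\sigma$ since $l\in\R$.

Near the critical time the pressure couples $W^+$ and $W^-$ at a rate at most $\jap{t-\eta/k}^{-1}$. The nonlinearity exchanges different $k$, so we must allow the largest of these rates. Its integral over $0\le t\le2|\eta|$ is of order $|\eta|^{1/2}$. This is the origin of the Gevrey-2 assumption.

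\section{Statement of main results}\label{sec:results}
Fix $0<\delta<1/2$. For $r,\lambda>0$ define
\[
\|F\|_{r,\lambda}=\sup_{m\ge0,\ k,\eta,z}\ \frac{r^m}{m!}\,e^{r|k|+\lambda|\eta|^{1/2}}\jap z^{1+\delta}\,|\p_z^m\hat F(k,\eta,z)| .
\]
By a solution on $[0,T]$ we mean one with $(u,b)\in C([0,T];H^3)$ and $\nabla\tilde p\in L^\infty(0,T;L^2)$. Such solutions are unique, by the usual energy estimate for a difference.

\begin{theorem}\label{thm:main}
Let $\alpha>0$, $\sigma\in\R$ and $0<r\le1$. There are $\lambda_0,\epsilon_0>0$, depending only on $\alpha,\delta,r$, with the following property. Let $u_\ini,b_\ini$ be divergence free, and suppose that $b_s+b_\ini$ is tangent to the surfaces $y=Y+\chi_\ini(x,Y,z)$, $Y\in\R$. Set
\[
(U_\ini,B_\ini)(X,Y,z)=(u_\ini,b_\ini)(X,Y+\chi_\ini(X,Y,z),z),
\]
and assume that
\[
\|(U_\ini,B_\ini,\chi_\ini)\|_{r,\lambda_0}=\epsilon\le\epsilon_0 .
\]
Then \eqref{eq:mhd} has a global solution with $(u,b)\in C([0,\infty);H^n)$ for all $n$, and the following hold for $t\ge0$ and all multi-indices $\beta$.
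\begin{itemize}
\item[(i)] \emph{Stability and decay.} We have $\|(u,b)(t)\|_{L^2}\les\epsilon$ and
\begin{equation}\label{eq:decay}
|u^1|\les\epsilon\jap{|z|-\alpha t}^{-3/4},\qquad |u^2|+|u^3|+|b|\les\epsilon\jap{|z|-\alpha t}^{-1-\delta}.
\end{equation}
\item[(ii)] \emph{Inviscid damping.} The field $\tilde b(t)$ is tangent to surfaces $y=Y+\chi(t,x-tY,Y,z)$ with
\begin{equation}\label{eq:surfaces}
|\p^\beta\chi|\les_\beta\epsilon,\qquad|\p^\beta\chi_{\neq}|\les_\beta\epsilon\jap t^{-1}.
\end{equation}
Define $\psi(t,y,z)$ by $y=\psi+\chi_0(t,\psi,z)$. Then $|\nabla\psi-e_2|\les\epsilon$ and
\begin{equation}\label{eq:damping}
\|u_{\neq}\cdot\nabla\psi\|_{L^\infty}+\|b_{\neq}\cdot\nabla\psi\|_{L^\infty}\les\epsilon\jap t^{-1}.
\end{equation}
\item[(iii)] \emph{Scattering.} The profiles $W^\pm(t,X,Y,z)=(u\pm b)(t,X+tY,Y+\chi,z)+\chi e_1$ satisfy $|\p^\beta W^\pm|\les_\beta\epsilon\jap{z\pm\alpha t}^{-1-\delta}$. There are smooth $W^\pm_\infty$ such that
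\begin{equation}\label{eq:scatter}
\big|\p^\beta\big(W^\pm(t,X\mp\alpha\sigma t,Y,z\mp\alpha t)-W^\pm_\infty(X,Y,z)\big)\big|\les_\beta\epsilon\jap t^{-\delta}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
If $b_\ini=0$ we may take $\chi_\ini=0$. The theorem then applies to every divergence free $u_\ini$ with $\|u_\ini\|_{r,\lambda_0}\le\epsilon_0$. Compact support in $y$ is allowed.
\end{remark}

\begin{remark}
By \eqref{eq:decay} the local limit is the Couette flow itself, rather than a nearby shear as in \cite{BM}. The rate in \eqref{eq:damping} is the linear rate found in \cite{Liss}. The waves tilt the magnetic surfaces by an angle $O(\epsilon)$, which is why $\nabla\psi$ appears in place of $e_2$. A similarly tilted component is used in \cite{WZ21}.
\end{remark}

The solutions of Theorem~\ref{thm:main} satisfy $\|\nabla(u,b)\|_{L^\infty}\les\epsilon\jap t$, and this growth really occurs.

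\begin{corollary}\label{cor:growth}
Let $u_*$ be divergence free, with $\|u_*\|_{r,\lambda_0}<\infty$ and $\p_x(\p_zu_*^1-\p_xu_*^3)\not\equiv0$. For all small $\epsilon>0$, the solution with data $(\epsilon u_*,0)$ satisfies
\[
\liminf_{t\to\infty}t^{-1}\|\p_yu(t)\|_{L^\infty}>0,\qquad\liminf_{t\to\infty}t^{-1}\|\p_yb(t)\|_{L^\infty}>0 .
\]
\end{corollary}

Our second theorem expresses the hypothesis on $b_\ini$ in the original variables and shows that it is necessary. Let $S_r\subset\mathbb C^3$ be the set where $|\operatorname{Im}x|,|\operatorname{Im}y|,|\operatorname{Im}z|<r$.

\begin{theorem}\label{thm:dichotomy}
Let $\alpha>0$, $\sigma\in\R$ and $0<r\le1$. Let $u_\ini,b_\ini$ be divergence free and extend holomorphically to $S_r$, with
\[
|u_\ini|+|b_\ini|\le\epsilon\jap{\operatorname{Re}y}^{-2}\jap{\operatorname{Re}z}^{-2-\delta}.
\]
There are $\epsilon_1,c,C>0$, depending only on $\alpha,\sigma,\delta,r$, such that the following holds for $\epsilon\le\epsilon_1$.
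\begin{itemize}
\item[(a)] If $y_+=y_-$ on every line of $b_s+b_\ini$, then all conclusions of Theorem~\ref{thm:main} hold, with constants that may also depend on $\sigma$. In particular $\|b(t)\|_{L^\infty}+\|b(t)\|_{L^1_zL^\infty_{x,y}}\le C\epsilon$ for all $t\geq 0$.
\item[(b)] If $y_+\ne y_-$ on some line, then every solution on $[0,t]$ with $\|b(t)\|_{L^\infty}\le\alpha/2$ satisfies
\[
\|b(t)\|_{L^1_zL^\infty_{x,y}}\ge c\,|y_+-y_-|\,t-C\epsilon .
\]
\end{itemize}
\end{theorem}

\section{Preliminaries and outline of the proof}\label{sec:outline}

\subsection{Reformulation of the equations}
In terms of $Z^\pm=\tilde u\pm\tilde b$, the system \eqref{eq:mhd} is
\begin{equation}\label{eq:els}
(\p_t+Z^\mp\cdot\nabla)Z^\pm=-\nabla\tilde p,\qquad\nabla\cdot Z^\pm=0 .
\end{equation}
Given a function $\chi(t,X,Y,z)$, we use the coordinates
\begin{equation}\label{eq:coords}
x=X+tY,\qquad y=Y+\chi(t,X,Y,z),
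\end{equation}
and let $P$ be the pressure in these coordinates. Put
\[
G=\nabla_L\chi,\qquad J=1+G_2,\qquad\Pi=\nabla_LP .
\]
At fixed $(t,x,z)$ we have $\p y/\p Y=J$, so \eqref{eq:coords} is a global diffeomorphism if $|G_2|\le1/2$. Define $W^\pm$ and $V^\pm$ by
\begin{equation}\label{eq:unknowns}
Z^\pm=Ye_1\pm b_s+W^\pm,\qquad V^{\pm,i}=JW^{\pm,i},\qquad V^{\pm,2}=W^{\pm,2}-G_iW^{\pm,i}.
\end{equation}
The system that we solve is
\begin{subequations}\label{eq:sys}
\begin{align}
\p_\mp V^\pm+\nabla_LP&=f^\pm,\label{eq:sysa}\\
\p_\pm\chi&=V^{\pm,2},\label{eq:sysb}\\
\nabla_L\cdot V^\pm&=\p_X\chi,\label{eq:sysc}
\end{align}
\end{subequations}
where
\begin{equation}\label{eq:f}
\begin{aligned}
f^{\pm,i}={}&-\p_j\big(J^{-1}V^{\mp,j}V^{\pm,i}\big)-G_2\Pi_i+G_i\Pi_2,\\
f^{\pm,2}={}&-J^{-1}\big(V^{-,j}\p_jV^{+,2}+V^{+,j}\p_jV^{-,2}\big)-J^{-2}V^{+,i}V^{-,j}\p_iG_j\\
&+G_i\Pi_i+J^{-1}(G_2-G_iG_i)\Pi_2 .
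\end{aligned}
\end{equation}
For \emph{arbitrary} vector fields $V^\pm,G,\Pi$, with $J=1+G_2$, the expressions \eqref{eq:f} satisfy
\begin{equation}\label{eq:fcompat}
f^{+,2}=f^{-,2},\qquad\nabla_L\cdot f^+=\nabla_L\cdot f^- .
\end{equation}
Also, since $[\p_\pm,\p_Y^L]=-\p_X$, equations \eqref{eq:sysb} and \eqref{eq:sysc} imply
\begin{equation}\label{eq:G}
\p_\pm G_i=\p_iV^{\pm,2},\qquad\p_\pm G_2=-\p_jV^{\pm,j}.
\end{equation}

\begin{lemma}\label{lem:reform}
Let $(V^\pm,\chi,P)$ be a classical solution of \eqref{eq:sys}--\eqref{eq:f}, smooth in space, with $|G_2|\le1/2$. Then $Z^\pm$ solves \eqref{eq:els}, and $\tilde b$ is tangent to the surfaces $Y=\mathrm{const}$.
\end{lemma}

\begin{proof}
If $\varphi(t,x,y,z)=F(t,X,Y,z)$, the chain rule gives
\begin{equation}\label{eq:chain}
\varphi_y=J^{-1}\p_Y^LF,\quad\varphi_x=\p_1F-G_1\varphi_y,\quad\varphi_z=\p_3F-G_3\varphi_y,\quad\varphi_t+Y\varphi_x=\p_tF-\p_t\chi\,\varphi_y .
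\end{equation}
Since $\p_iJ=\p_Y^LG_i$, it follows that
\begin{equation}\label{eq:div}
J\,\nabla\cdot Z^\pm=\nabla_L\cdot V^\pm-\p_X\chi ,
\end{equation}
which vanishes by \eqref{eq:sysc}. By \eqref{eq:chain} and \eqref{eq:sysb}, the operator $\p_t+Z^\pm\cdot\nabla$ becomes
\[
D_\pm=\p_\pm+W^{\pm,j}\p_j .
\]
In particular $D_\pm Y=0$, so $\tilde b\cdot\nabla Y=0$. The first equation in \eqref{eq:els} is now equivalent to
\begin{equation}\label{eq:W}
D_\mp W^{\pm,i}=-\Pi_i+J^{-1}G_i\Pi_2,\qquad D_\mp W^{\pm,2}=-J^{-1}\Pi_2 .
\end{equation}
By \eqref{eq:G},
\begin{equation}\label{eq:cons}
JD_\mp F=\p_\mp(JF)+\p_j(V^{\mp,j}F).
\end{equation}
Hence $J$ times the first equation in \eqref{eq:W} is component $i$ of \eqref{eq:sysa}. Using \eqref{eq:G} again,
\begin{align*}
D_\mp W^{\pm,2}-G_iD_\mp W^{\pm,i}&=D_\mp V^{\pm,2}+W^{\pm,i}D_\mp G_i\\
&=\p_\mp V^{\pm,2}+W^{-,j}\p_jV^{+,2}+W^{+,j}\p_jV^{-,2}+W^{+,i}W^{-,j}\p_i\p_j\chi .
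\end{align*}
The same combination of the right-hand sides of \eqref{eq:W} is $G_i\Pi_i-J^{-1}(1+G_iG_i)\Pi_2$. Equality of the two is the second component of \eqref{eq:sysa}. Thus \eqref{eq:sysa} is equivalent to \eqref{eq:W}.
\end{proof}

The initial data are $\chi_\ini$ and the fields $V^\pm_\ini$ obtained through \eqref{eq:unknowns} from $W^\pm_\ini=U_\ini\pm B_\ini+\chi_\ini e_1$. By \eqref{eq:div}, the incompressibility and tangency assumptions of Theorem~\ref{thm:main} say exactly that
\begin{equation}\label{eq:datacompat}
\nabla\cdot V^\pm_\ini=\p_X\chi_\ini,\qquad V_\ini^{+,2}-V_\ini^{-,2}=2\alpha\p_\sigma\chi_\ini .
\end{equation}

\subsection{The majorant norm}

\subsubsection{Weights for the wave fronts}
Let $s_\pm=t\pm z/\alpha$, so that $\p_\mp s_\pm=0$ and $\p_\pm s_\pm=2$. Define
\begin{gather*}
g(s)=\jap s^{-1-\delta},\qquad h(s)=\int_s^\infty g,\qquad g_\pm=g(s_\pm),\qquad\Gamma_\pm=g_\pm+g(t),\\
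\Phi(t,z)=h(s_+)+h(s_-)+h(t),\qquad\omega(t,z)=\min\Big\{1,\frac{\alpha(1+t)}{|z|}\Big\}^{1+\delta}.
\end{gather*}
Then
\begin{equation}\label{eq:Phi}
0\le\Phi\le3\|g\|_{L^1(\R)},\qquad|\p_z\Phi|\le1/\alpha,\qquad-\p_\pm\Phi\ge\Gamma_\pm .
\end{equation}
The function $\omega$ is nondecreasing in $t$, both at fixed $z$ and along the lines $s_\pm=\mathrm{const}$. Moreover
\begin{equation}\label{eq:omega}
\Gamma_\pm\,\omega\approx g_\pm,\qquad\Gamma_+\Gamma_-\,\omega\approx g(t)(g_++g_-).
\end{equation}
Indeed, if $|z|\le2\alpha(1+t)$ then $\omega\approx1$ and $g(t)\les g_\pm$. Otherwise $g_\pm\approx|z|^{-1-\delta}\approx g(t)\omega$. The second relation follows from the first, because $\max\{s_+,s_-\}\ge t$ gives $\min\{\Gamma_+,\Gamma_-\}\approx g(t)$.

\subsubsection{Weights for the critical times}
Let $L\ge2$. Let $d(t,\eta)$ be the distance from $t$ to the set $\{0\}\cup\{|\eta|/n:n=1,2,\dots\}$, and put
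\[
t_1=L\jap\eta,\qquad t_2=(Lt_1)^2,\qquad
\rho(t,\eta)=\frac{\min\{1,t_1/t\}}{\jap{d(t,\eta)}},\qquad I(t,\eta)=\int_t^\infty\rho(t',\eta)\,dt' .
\]
Since $|t-\eta/k|\ge d(t,\eta)$ for all $k\ne0$,
\begin{equation}\label{eq:rhores}
\frac{|k|}{\sqrt{k^2+(\eta-kt)^2}}\le\rho(t,\eta)\qquad\text{for }k\ne0,\ t\le t_1 .
\end{equation}
The function $d$ is $1$-Lipschitz in each variable, and $d(t,0)=t$. Therefore
\begin{equation}\label{eq:rhomod}
\rho(t,\eta')\les\jap{\eta-\eta'}^2\rho(t,\eta),\qquad\rho(t,\eta)\les_L\jap\eta^2g(t).
\end{equation}
For $\lambda>0$ we set
\[
w(t,\eta)=e^{-\lambda|\eta|^{1/2}-(L+1)I(t,\eta)}\min\Big\{1,\frac{1+t}{t_2}\Big\}^2 .
\]

\subsubsection{Definition of the norm}
Write $\xi=(m,k,\eta)$, where $m\ge0$ counts derivatives in $z$. Let $\kappa=1+m+|k|$ and $[\xi]=\kappa+|\eta|$. The majorant and the two rates are
\begin{equation}\label{eq:M}
M(t,z,\xi)=m!\,R^me^{-r|k|/2}\,[\xi]^{-14}\,\omega(t,z)\,e^{-\theta\kappa\Phi(t,z)}\,w(t,\eta),\qquad E_\pm=\kappa\Gamma_\pm+L\rho .
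\end{equation}
Let $q(\eta)=1+|\eta|^{-\delta}$. This factor accounts for the slow decay in $z$ of the $X$-averaged pressure. It is locally square integrable because $\delta<1/2$. For a positive weight $A(t,z,\xi)$ define
\[
\|F\|_A=\sup_{t\ge0,\ z,\ \xi}\frac{|\p_z^m\hat F(t,k,\eta,z)|}{q\,A\,M}.
\]
Let $\X(A)$ be the Banach space of $F$ with finite norm such that $\hat F$ is measurable and each $\p_z^m\hat F$ is continuous in $(t,z)$ for $\eta\ne0$. For initial data the supremum is restricted to $t=0$.

\subsubsection{Choice of constants}
We first fix
\[
\theta=\min\Big\{\frac\alpha6,\frac r{12\|g\|_{L^1}}\Big\},\qquad R=\frac{2^{16}}r .
\]
Then $\theta\le1$ and $\theta\Phi\le r/4$. Displaying only the dependence on $m$, we have
\begin{equation}\label{eq:Mratio}
2(m+1)M(m)\le M(m+1)\le R(m+1)M(m).
\end{equation}
All weights below satisfy $A(m+1)\approx A(m)$, and so
\begin{equation}\label{eq:deriv}
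\|\p_jF\|_{\kappa A}\les\|F\|_A .
\end{equation}
Next $L$ is fixed in Proposition~\ref{prop:linear}, independently of $\lambda$. Then $\lambda$ is fixed in \eqref{eq:lambda}, and $\lambda_0=3\lambda$. The constant $\epsilon_0$ is chosen last.

\subsection{Fixed point argument}\label{sec:fixed}
For $\mathcal U=(V^+,V^-,G,\Pi)$ let
\[
\|\mathcal U\|=\|V^+\|_{E_+}+\|V^-\|_{E_-}+\|G\|_\kappa+\|\Pi\|_{E_+E_-}.
\]
The proof rests on two propositions, proved in Secs.~\ref{sec:lin} and \ref{sec:nonlin}.

\begin{proposition}\label{prop:linear}
If $L$ is large enough in terms of $\alpha,\delta,r$, the following holds for every $\lambda>0$. Let the data satisfy \eqref{eq:datacompat}, let $f^\pm$ be given fields satisfying \eqref{eq:fcompat}, and suppose that
\[
\mathcal D=\|(V_\ini^+,V_\ini^-,\chi_\ini,\nabla\chi_\ini)\|_\kappa+\|(f^+,f^-)\|_{E_+E_-/q}<\infty .
\]
Then \eqref{eq:sys} has a global solution, depending linearly on the data and forcing, with
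\[
\|(V^+,V^-,\nabla_L\chi,\nabla_LP)\|+\|\chi\|_\kappa\les_L\mathcal D .
\]
\end{proposition}

\begin{proposition}\label{prop:nonlinear}
Let $\lambda$ be given by \eqref{eq:lambda}. If $\|\mathcal U\|$ and $\|\mathcal U'\|$ are small enough, the expressions \eqref{eq:f} satisfy
\begin{equation}\label{eq:quad}
\|f^\pm(\mathcal U)-f^\pm(\mathcal U')\|_{E_+E_-/q}\les_L(\|\mathcal U\|+\|\mathcal U'\|)\,\|\mathcal U-\mathcal U'\| .
\end{equation}
Under the assumptions of Theorem~\ref{thm:main}, with $\epsilon\le1$,
\begin{equation}\label{eq:databound}
\|(V_\ini^+,V_\ini^-,\chi_\ini,\nabla\chi_\ini)\|_{\kappa/q}\les_L\epsilon .
\end{equation}
\end{proposition}

Given $\mathcal U$, solve \eqref{eq:sys} with our initial data and the forcing $f^\pm(\mathcal U)$, which satisfies \eqref{eq:fcompat}. Let $\mathcal S(\mathcal U)=(V^+,V^-,\nabla_L\chi,\nabla_LP)$ be the result. Since $f^\pm(0)=0$, the two propositions show that $\mathcal S$ is a contraction of the ball of real fields with $\|\mathcal U\|\le C\epsilon$, for a suitable $C$ and small $\epsilon_0$. Its fixed point is a global solution of \eqref{eq:sys}--\eqref{eq:f} with
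\begin{equation}\label{eq:final}
\|V^+\|_{E_+}+\|V^-\|_{E_-}+\|(\chi,G)\|_\kappa+\|\Pi\|_{E_+E_-}\les_L\epsilon .
\end{equation}
We deduce Theorem~\ref{thm:main} from \eqref{eq:final} in Sec.~\ref{sec:physical}.

\section{Estimates on the weights}

\subsection{Dependence on the frequency}

\begin{lemma}\label{lem:I}
There is a constant $C_L$ such that, for all $t,\eta,\eta'$,
\[
I(t,\eta)\le C_L(1+|\eta|^{1/2}),\qquad|I(t,\eta)-I(t,\eta')|\le C_L(1+|\eta-\eta'|^{1/2}).
\]
\end{lemma}

\begin{proof}
Since $I$ is even in $\eta$, we may assume $0\le\eta'\le\eta$. For $t\ge\eta$ we have $d=t-\eta$, so $\int_\eta^\infty\rho\,dt\les_L\log(2+\eta)$. This gives the first bound if $\eta\le1$. For $\eta\ge1$ let $N=\lfloor\eta^{1/2}\rfloor$. The interval $[0,\eta/N]$ contributes at most $2\eta^{1/2}$. For $1\le n<N$, the interval $[\eta/(n+1),\eta/n]$ has length at most $\eta/n^2$. Since $\rho\le d^{-3/4}$, it contributes $O(\eta^{1/4}n^{-1/2})$. The sum over $n$ is $O(\eta^{1/2})$, and the first bound follows.

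Let $D=\eta-\eta'$. If $\eta\le2$ or $D\ge\eta/2$, the second bound follows from the first. Otherwise $\tau=\eta'/\eta\in[1/2,1]$. We have $d(\tau t,\eta')=\tau d(t,\eta)$, and $\tau\jap a\le\jap{\tau a}\le\jap a$ for all $a$. Hence
\[
\tau\rho(t,\eta)\le\tau\rho(\tau t,\eta')\le\tau^{-1}\rho(t,\eta).
\]
Integrating in time gives
\[
|I(\tau t,\eta')-I(t,\eta)|\le(\tau^{-1}-1)I(0,\eta)\les_L D\eta^{-1/2}\le D^{1/2}.
\]
It remains to bound the integral of $\rho(\cdot,\eta')$ over $[\tau t,t]$ for $t>0$. This interval has length $Dt/\eta$. The points $\eta'/n$ in it have $\eta'/t\le n\le\eta/t$, so they cut it into at most $2+D/t$ pieces. On each piece $d(\cdot,\eta')$ is at least the distance to the endpoints. So the integral of $\jap d^{-1}\le d^{-1/2}$ over a piece is bounded by a constant times the square root of its length. By Cauchy--Schwarz and $D\le\eta$,
\[
\int_{\tau t}^t\rho(t',\eta')\,dt'\les_L\min\Big\{1,\frac\eta t\Big\}\Big(\Big(2+\frac Dt\Big)\frac{Dt}\eta\Big)^{1/2}\les D^{1/2}.\qedhere
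\]
\end{proof}

With $C_L$ from Lemma~\ref{lem:I}, we fix
\begin{equation}\label{eq:lambda}
\lambda=2(L+1)C_L+2 .
\end{equation}
Then
\begin{equation}\label{eq:w}
w(0,\eta)\gtrsim_Le^{-2\lambda|\eta|^{1/2}},\qquad w(t,\eta')\,w(t,\eta'')\les_Lw(t,\eta'+\eta'').
\end{equation}
The first bound is immediate from the lemma. For the second, let $|\eta''|\le|\eta'|$, so that $|\eta'+\eta''|^{1/2}\le|\eta'|^{1/2}+\frac12|\eta''|^{1/2}$. Using the lemma and $w(t,\eta'')\le e^{-\lambda|\eta''|^{1/2}}$, we get
\[
\frac{w(t,\eta')w(t,\eta'')}{w(t,\eta'+\eta'')}\les_L\jap{\eta''}^4\exp\Big(\big((L+1)C_L-\tfrac\lambda2\big)|\eta''|^{1/2}\Big)\les1 .
\]

\subsection{Integration along characteristics}
It is important that the constants in the next lemma do not depend on $L$ or $\lambda$.

\begin{lemma}\label{lem:transport}
Fix $\xi$. Along any line $s_\pm=\mathrm{const}$, parametrized by time,
\begin{equation}\label{eq:char}
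(E_\pm M)(t')\les(E_\pm M)(t)\quad(0\le t'\le t),\qquad\int_0^t(E_+E_-M)(t')\,dt'\les(E_\pm M)(t).
\end{equation}
At fixed $z$, the function $M$ is nondecreasing in $t$ and
\begin{equation}\label{eq:vertical}
\int_0^t\big((E_++E_-)M\big)(t')\,dt'\les M(t).
\end{equation}
\end{lemma}

\begin{proof}
Up to a factor depending only on $\xi$, we have $M=M_1M_2\,\omega$, where
\[
M_1=e^{-\theta\kappa\Phi-LI},\qquad M_2=e^{-I}\min\{1,(1+t)/t_2\}^2 .
\]
By \eqref{eq:Phi}, $\p_\pm M_1\ge\theta E_\pm M_1$. Since $2\p_t=\p_++\p_-$ and $M_2\omega$ is nondecreasing, the statements at fixed $z$ follow. On a line $s_\pm=\mathrm{const}$ the time derivative is $\p_\mp$, so $M_1$ increases and $\int_0^tE_\mp M_1\,dt'\le\theta^{-1}M_1(t)$. Both parts of \eqref{eq:char} therefore follow once we show that
\begin{equation}\label{eq:almost}
(E_\pm M_2\omega)(t')\les(E_\pm M_2\omega)(t)\qquad\text{for }t'\le t
\end{equation}
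on this line.

By \eqref{eq:omega}, $\kappa\Gamma_\pm M_2\omega\approx\kappa g_\pm M_2$, and the right-hand side is nondecreasing on the line. This handles the first part of $E_\pm$. For the part $L\rho$ we consider three ranges.
\begin{itemize}
\item On $[0,t_1]$ we have $|\p_t\rho|\le\rho^2$. So $\rho e^{-I}$, and hence $\rho M_2$, is nondecreasing.
\item For $t\ge t_1$ we have $d=t-|\eta|\approx t$, so $\rho\approx t_1/t^2$. On $[t_1,t_2]$ this gives $\rho M_2\approx t_1t_2^{-2}e^{-I}$, which is nondecreasing.
\item For $t\ge t_2$ we have $L\rho\les t^{-3/2}\les\kappa\Gamma_\pm$.
\end{itemize}
The first two facts give \eqref{eq:almost} when $t\le t_2$. If $t>t_2$, put $t''=\max\{t',t_2\}$. Then
\[
(L\rho M_2\omega)(t')\les(L\rho M_2\omega)(t'')\les(\kappa\Gamma_\pm M_2\omega)(t'')\les(\kappa\Gamma_\pm M_2\omega)(t).\qedhere
\]
\end{proof}

\section{Linear estimates}\label{sec:lin}
In this section $(k,\eta)$ is fixed, with $\eta\neq0$. The parameter $\lambda$ then enters $M$ only through a constant factor and plays no role.

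\subsection{The pressure}
Let $a=\sqrt{k^2+(\eta-kt)^2}$. On our mode $\Delta_L=\p_z^2-a^2$, and $\Delta_L^{-1}$ is convolution in $z$ with $-(2a)^{-1}e^{-a|z|}$. The next lemma shows that this nonlocal operator respects a radius of analyticity that depends on $z$.

\begin{lemma}\label{lem:elliptic}
Fix $t$. Let $A$ be $E_++E_-$ or $E_+E_-$, and write $B_m(z)=(AM)(t,z,m,k,\eta)$. Suppose that $|\p_z^mF|\le B_m$ for all $m$, and let $\varphi=(\p_z^2-a^2)^{-1}F$. Then, for all $m$,
\[
a^2|\p_z^m\varphi|+a|\p_z^{m+1}\varphi|+|\p_z^{m+2}\varphi|\le KB_m ,
\]
where $K\les1$ if $a\ge1$, and $K\les_L|\eta|^{-\delta}$ if $a<1$ and $A=E_+E_-$.
\end{lemma}

\begin{proof}
Let $Q_m=a^2|\p_z^m\varphi|+a|\p_z^{m+1}\varphi|$. Since $\p_z^{m+2}\varphi=a^2\p_z^m\varphi+\p_z^mF$, it suffices to bound $Q_m$. The same identity gives $Q_{m+1}\le a(Q_m+B_m)$. By \eqref{eq:Mratio}, $B_{m+1}\ge2(m+1)B_m$. So, for $K\ge1$ and $m+1\ge a$,
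\[
Q_m\le KB_m\quad\Longrightarrow\quad Q_{m+1}\le KB_{m+1}.
\]
By induction we need only treat $m\le a$. For these $m$ we use the kernel:
\begin{equation}\label{eq:kernel}
Q_m(z)\le a\int_\R e^{-a|z-z'|}B_m(z')\,dz' .
\end{equation}

Suppose that $a\ge1$. Then $\kappa\le3a$, so $\theta\kappa|\p_z\Phi|\le a/2$. The values of each of $E_+,E_-,\omega$ at $z'$ and $z$ differ by a factor $O(\jap{z-z'}^2)$. This is uniform in $L$, because $L\rho$ does not depend on $z$. Thus
\[
B_m(z')\les\jap{z-z'}^6e^{a|z-z'|/2}B_m(z),
\]
and \eqref{eq:kernel} gives $Q_m\les B_m$.

Suppose that $a<1$ and $A=E_+E_-$. Then $k=0$, $a=|\eta|$, and only $m=0$ remains. By \eqref{eq:rhomod}, $E_\pm\approx_L\Gamma_\pm$. By \eqref{eq:omega}, $B_0\approx_Lc(t,\eta)(g_++g_-)$ for some $c(t,\eta)>0$. Now $ae^{-a|z|}\les a^{-\delta}\jap z^{-1-\delta}$, and the convolution in $z$ of $\jap z^{-1-\delta}$ with $g_\pm$ is $O(g_\pm)$. Hence $Q_0\les_La^{-\delta}B_0$.
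\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}
Fix $T>0$. Until the last paragraph of the proof, all norms are restricted to our mode and to $0\le t\le T$.

\subsubsection{Construction of the solution}
We solve $\p_\mp V^\pm=f^\pm-\Pi$ with $\Pi=\Pi^f+\Pi^V$, where
\begin{equation}\label{eq:Pi}
\Pi^f=\nabla_L\Delta_L^{-1}\nabla_L\cdot f^\pm,\qquad\Pi^V=-\nabla_L\Delta_L^{-1}\p_X(V^{+,2}+V^{-,2}).
\end{equation}
By \eqref{eq:fcompat}, $\Pi^f$ does not depend on the sign. Lemma~\ref{lem:elliptic} gives
\begin{equation}\label{eq:Pif}
\|\Pi^f\|_{E_+E_-}\les_L\|f^\pm\|_{E_+E_-/q}\le\mathcal D .
\end{equation}
On our mode $\p_\mp=\p_t\mp\alpha\p_z\mp\mathrm i\alpha\sigma k$. It is inverted by integrating along $s_\pm=\mathrm{const}$ against a factor of modulus one.

For $k=0$ we have $\Pi^V=0$, so this determines $V^\pm$. For $k\ne0$ it gives a linear Volterra equation. On $[0,T]$ we have $g(T)\le\Gamma_\pm\le2$, so $E_+$ and $E_-$ are comparable with a constant depending on $T$. By Lemma~\ref{lem:elliptic} and the first part of \eqref{eq:char}, the $n$th power of the Volterra operator has norm at most $C_T^n/n!$ on $\X(E_+)\times\X(E_-)$. The inhomogeneous term lies in this space by \eqref{eq:char}, \eqref{eq:Pif} and $E_\pm|_{t=0}\ge\kappa$. Hence there is a unique solution, and its norm on $[0,T]$ is finite.

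Define $\chi=\chi_\ini+\frac12\int_0^t(V^{+,2}+V^{-,2})\,dt'$. Since $f^{+,2}=f^{-,2}$,
\[
\p_t\big(V^{+,2}-V^{-,2}-2\alpha\p_\sigma\chi\big)=0 .
\]
Together with \eqref{eq:datacompat}, this gives \eqref{eq:sysb}. Then \eqref{eq:Pi} gives
\[
\p_\mp\big(\nabla_L\cdot V^\pm-\p_X\chi\big)=\nabla_L\cdot(f^\pm-\Pi)-\p_XV^{\pm,2}-\p_XV^{\mp,2}=0,
\]
and \eqref{eq:sysc} follows from \eqref{eq:datacompat}. In particular $G=\nabla_L\chi$ satisfies \eqref{eq:G}.

\subsubsection{Transport estimates}
Let
\[
\mathcal N=\|V^+\|_{E_+}+\|V^-\|_{E_-}+\|(\chi,G)\|_\kappa .
\]
Averaging the two signs in \eqref{eq:G} expresses $\p_tG$ through $X$ and $z$ derivatives of $V^\pm$. So \eqref{eq:deriv} and \eqref{eq:vertical} give
\[
\|(\chi,G)\|_\kappa\les\mathcal D+\|V^+\|_{E_+}+\|V^-\|_{E_-}.
\]
Thus $\mathcal N<\infty$. Estimating $V^\pm$ by \eqref{eq:char}, we obtain
\begin{equation}\label{eq:N}
\mathcal N\les\mathcal D+\|\Pi^f\|_{E_+E_-}+\|\Pi^V\|_{E_+E_-},
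\end{equation}
with a constant independent of $L$, $T$ and the mode.

\subsubsection{Linear pressure term}
We claim that
\begin{equation}\label{eq:absorb}
\|\Pi^V\|_{E_+E_-}\les L^{2\delta-1}\mathcal N .
\end{equation}
We may assume $k\ne0$. By Lemma~\ref{lem:elliptic}, at each time the operator $\nabla_L\Delta_L^{-1}\p_X$ has norm $O(|k|/a)$ for both weights in that lemma.

If $t\le t_1$, we use \eqref{eq:rhores} and $L\rho\le\min\{E_+,E_-\}$ to get
\[
|\p_z^m\hat\Pi^V|\les\mathcal N\rho\,(E_++E_-)\,qM\le2L^{-1}\mathcal N\,E_+E_-\,qM .
\]
If $t\ge t_1$, then $t\ge L$ and $|\eta-kt|\ge|k|t/2$. From \eqref{eq:sysc} and the definition of $G_2$,
\[
\mathrm i(\eta-kt)\hat V^{\pm,2}=\frac k{\eta-kt}\hat G_2-\mathrm ik\hat V^{\pm,1}-\p_z\hat V^{\pm,3}.
\]
Using \eqref{eq:deriv} and then $E_\pm\ge\kappa g(t)$, we find
\[
|\p_z^m\hat V^{\pm,2}|\les\mathcal N\Big(\frac\kappa{t^2}+\frac{\kappa E_\pm}t\Big)qM\les t^{2\delta}\mathcal N\,E_+E_-\,qM .
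\]
Since $|k|/a\le2/t$, this gives $|\p_z^m\hat\Pi^V|\les t^{2\delta-1}\mathcal N E_+E_-\,qM$. This proves \eqref{eq:absorb}.

Because $\delta<1/2$, we can fix $L$ so large that the last term of \eqref{eq:N} is at most $\mathcal N/2$, constant included. With \eqref{eq:Pif} we obtain $\mathcal N+\|\Pi\|_{E_+E_-}\les_L\mathcal D$, uniformly in $T$ and in the mode. The construction is measurable in $\eta$ and preserves real fields. Finally, $\Pi$ is smooth, $\nabla_L\times\Pi=0$, and $\Pi_1$ has zero mean in $X$. Hence $\Pi=\nabla_LP$ for a function $P$ that is periodic in $X$. \qed

\section{Nonlinear estimates}\label{sec:nonlin}
Let $A_\pm=E_\pm/\kappa=\Gamma_\pm+L\rho/\kappa$. The three kinds of unknowns belong to the spaces
\[
G\in\X(\kappa),\qquad V^\pm\in\X(\kappa A_\pm),\qquad\Pi\in\X(\kappa^2A_+A_-).
\]
In a product, the factors $A_\pm$ multiply but the powers of $\kappa$ do not add.

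\begin{lemma}\label{lem:product}
Let $n,n'\in\{1,2\}$, and suppose that $A$, $A'$ and $AA'$ all belong to $\{1,A_+,A_-,A_+A_-\}$. Then
\[
\|FF'\|_{\kappa^{\max\{n,n'\}}AA'/q}\les_L\|F\|_{\kappa^nA}\,\|F'\|_{\kappa^{n'}A'} .
\]
The estimate also holds at each fixed time.
\end{lemma}

\begin{proof}
Fix $(t,z)$, and suppose that both norms on the right equal one. By the Leibniz rule, $|\p_z^m\widehat{FF'}|$ is bounded by the sum and integral, over $\xi'+\xi''=\xi$, of
\begin{equation}\label{eq:integrand}
\frac{m!}{m'!\,m''!}\,(q\kappa^nAM)(\xi')\,(q\kappa^{n'}A'M)(\xi'').
\end{equation}
By symmetry it is enough to treat the region where $\ell:=[\xi'']\le[\xi']$. There $[\xi]\le2[\xi']$. We also have $|k|\le|k'|+|k''|$, $\kappa(\xi)\le\kappa(\xi')+\kappa(\xi'')$, $\Phi\ge0$ and $\omega\le1$. Together with \eqref{eq:w}, these give
\[
\frac{m!}{m'!\,m''!}M(\xi')M(\xi'')\les_L\ell^{-14}M(\xi).
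\]
Next, $\kappa(\xi'')\le\ell$ and $\ell^{-1}\le\kappa(\xi')/\kappa(\xi)\le\ell$. By \eqref{eq:rhomod},
\[
A_\pm(\xi')\les\ell^3A_\pm(\xi),\qquad A_\pm(\xi'')\les_L\ell^2\Gamma_\pm\le\ell^2A_\pm(\xi).
\]
At most two factors $A_\pm$ occur, so these comparisons cost at most $\ell^{10}$. Hence \eqref{eq:integrand} is
\[
\les_L\ell^{-4}\,q(\eta')q(\eta'')\,(\kappa^nAA'M)(\xi).
\]
The sum of $\ell^{-4}$ over $m'',k''$ is $O(\jap{\eta''}^{-2})$. Finally,
\[
\int_\R\jap{\eta''}^{-2}q(\eta-\eta'')q(\eta'')\,d\eta''\les1
\]
uniformly in $\eta$, by Cauchy--Schwarz and $2\delta<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonlinear}]
Since $q\ge1$, Lemma~\ref{lem:product} can be iterated. In particular $\X(\kappa)$ is a Banach algebra up to a constant. So $J^{-1}-1=\sum_{n\ge1}(-G_2)^n$ is an analytic function of $G_2$ near the origin of $\X(\kappa)$. Multiplication by $J^{-1}$ or by a component of $G$ preserves each space in the lemma. Apart from such factors, \eqref{eq:f} contains four types of terms. We bound them by Lemma~\ref{lem:product} and \eqref{eq:deriv}:
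\begin{align*}
\|\p_j(J^{-1}V^+V^-)\|_{\kappa^2A_+A_-/q}&\les\|J^{-1}V^+V^-\|_{\kappa A_+A_-/q}\les_L\|\mathcal U\|^2,\\
\|V^\mp\p_jV^\pm\|_{\kappa^2A_+A_-/q}&\les_L\|V^\mp\|_{\kappa A_\mp}\|\p_jV^\pm\|_{\kappa^2A_\pm}\les\|\mathcal U\|^2,\\
\|V^+V^-\p_iG\|_{\kappa^2A_+A_-/q}&\les_L\|V^+V^-\|_{\kappa A_+A_-}\|\p_iG\|_{\kappa^2}\les_L\|\mathcal U\|^3,\\
\|G\,\Pi\|_{\kappa^2A_+A_-/q}&\les_L\|G\|_\kappa\|\Pi\|_{\kappa^2A_+A_-}\le\|\mathcal U\|^2 .
\end{align*}
Here a product of vectors stands for any product of their components. Each term is multilinear in $V^\pm,G,\Pi,J^{-1}$ and at least quadratic in $\mathcal U$. Since $\kappa^2A_+A_-=E_+E_-$, taking differences one factor at a time gives \eqref{eq:quad}.

For the data, $\theta\Phi\le r/4$, the choice of $R$, and \eqref{eq:w} imply
\[
[\xi]\,m!\,r^{-m}e^{-r|k|-3\lambda|\eta|^{1/2}}\jap z^{-1-\delta}\les_LM(0,z,\xi).
\]
With $\lambda_0=3\lambda$ this gives $\|(W^\pm_\ini,\chi_\ini,\nabla\chi_\ini)\|_{\kappa/q}\les_L\epsilon$. Then \eqref{eq:databound} follows from \eqref{eq:unknowns} and Lemma~\ref{lem:product} at $t=0$.
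\end{proof}

\section{Estimates in the original variables}\label{sec:physical}
We now prove Theorem~\ref{thm:main} and Corollary~\ref{cor:growth}. The constants $L$ and $\lambda$ are fixed, and we no longer track them.

We have $E_\pm\les\kappa\jap\eta^2\Gamma_\pm$ and $M\le m!R^me^{-r|k|/2-2|\eta|^{1/2}}\omega$. So Fourier inversion, Plancherel's theorem and \eqref{eq:omega} give
\begin{equation}\label{eq:pointwise}
\|\p^\beta F(t,\cdot,\cdot,z)\|_{L^2\cap L^\infty(\T\times\R)}\les_\beta
\begin{cases}
\omega\,\|F\|_\kappa,\\
g_\pm\,\|F\|_{E_\pm},\\
g(t)(g_++g_-)\,\|F\|_{E_+E_-}.
\end{cases}
\end{equation}
By \eqref{eq:final}, $|G_2|\le1/2$ for small $\epsilon_0$. Lemma~\ref{lem:reform} then gives a global solution of \eqref{eq:mhd} with the prescribed data. In the coordinates \eqref{eq:coords},
\begin{equation}\label{eq:ub}
u=\tfrac12(W^++W^-)-\chi e_1,\qquad b=\tfrac12(W^+-W^-).
\end{equation}
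Lemma~\ref{lem:product} gives $\|W^\pm\|_{E_\pm}\les\epsilon$. This proves the bound on $W^\pm$ in (iii) and the second estimate in \eqref{eq:decay}. On bounded time intervals, all derivatives of the map \eqref{eq:coords} and of its inverse are bounded. Thus \eqref{eq:pointwise} also gives $(u,b)\in C([0,\infty);H^n)$ for all $n$, and $\nabla\tilde p\in L^\infty L^2$.

\subsection{Nonzero modes and inviscid damping}
The definition of $G_2$ and \eqref{eq:sysc} can be written as
\[
t\p_X\chi=\p_Y\chi-G_2,\qquad t\p_XV^{\pm,2}=\p_YV^{\pm,2}+\p_jV^{\pm,j}-\p_X\chi .
\]
With \eqref{eq:pointwise} and Poincar\'e's inequality on $\T$, these yield
\begin{equation}\label{eq:nonzero}
\|\p^\beta\chi_{\neq}(t,\cdot,\cdot,z)\|_{L^2\cap L^\infty}\les_\beta\frac{\epsilon\,\omega}{\jap t}\les\frac\epsilon{1+t+|z|},\qquad|V^{\pm,2}_{\neq}|\les\frac\epsilon{\jap t}.
\end{equation}
This gives \eqref{eq:surfaces}. Since $|\nabla\chi_0|\les\epsilon$, the function $\psi$ is well defined, and
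\[
\nabla\psi=(1+\p_Y\chi_0)^{-1}(0,1,-\p_z\chi_0),
\]
with the right-hand side evaluated at $(t,\psi,z)$. At a point with label $Y$ we have $Y+\chi=\psi+\chi_0(t,\psi,z)$. So $|Y-\psi|\les\epsilon\jap t^{-1}$ by \eqref{eq:nonzero}. Using \eqref{eq:unknowns} and \eqref{eq:nonzero}, we get
\[
W^{\pm,2}-\p_z\chi_0(t,\psi,z)W^{\pm,3}=V^{\pm,2}+O(\epsilon\jap t^{-1})=V_0^{\pm,2}(t,\psi,z)+O(\epsilon\jap t^{-1}).
\]
Hence $(u\pm b)\cdot\nabla\psi$ differs from a function of $(t,y,z)$ by $O(\epsilon\jap t^{-1})$. Subtracting the average in $x$ proves \eqref{eq:damping}.

\subsection{Zero mode estimates}
By \eqref{eq:ub} and \eqref{eq:nonzero}, part (i) will follow from pointwise and $L^2$ bounds on $\chi_0$. The planar fields $v^\pm=(V_0^{\pm,2},V_0^{\pm,3})$ are divergence free in $(Y,z)$, and
\begin{equation}\label{eq:chi0}
2\alpha\p_z\chi_0=V_0^{+,2}-V_0^{-,2},\qquad2\alpha\p_Y\chi_0=-(V_0^{+,3}-V_0^{-,3}).
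\end{equation}
The first identity comes from \eqref{eq:sysb}. To get the second, differentiate the first in $Y$, use \eqref{eq:sysc}, and integrate from $z=\infty$.

Combining the second identity with \eqref{eq:final} gives
\[
|\hat\chi(t,0,\eta,z)|\les\epsilon\,q(\eta)\,e^{-|\eta|^{1/2}}\min\Big\{1,\frac{g_++g_-}{|\eta|}\Big\}.
\]
Integration in $\eta$ yields $|\chi_0|\les\epsilon(g_++g_-)^{1-\delta}$. Since $(1+\delta)(1-\delta)>3/4$, this completes the proof of \eqref{eq:decay}.

For the $L^2$ bound, \eqref{eq:chi0} shows that it suffices to prove $\|v^\pm(t)\|_{\dot H^{-1}(\R^2)}\les\epsilon$. At $t=0$, the stream function $\varphi$ of $v^\pm$ satisfies $\mathrm i\eta\hat\varphi=\hat V^{\pm,3}_0$ and $\p_z\hat\varphi=-\hat V_0^{\pm,2}$. By \eqref{eq:databound},
\[
|\hat\varphi|\les\epsilon\min\{\jap z^{-\delta},|\eta|^{-1}\jap z^{-1-\delta}\},\qquad\text{so}\qquad\|\varphi\|_{L^2}^2\les\epsilon^2\int_\R\jap z^{-1-2\delta}dz\les\epsilon^2 .
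\]
To propagate this bound we put the equations in divergence form. By \eqref{eq:unknowns} and \eqref{eq:sysc},
\[
JW^{\pm,2}=V^{\pm,2}+\nabla_L\cdot(\chi V^\pm)-\chi\p_X\chi .
\]
Also $G_2\Pi_3-G_3\Pi_2=\p_Y^L(\chi\Pi_3)-\p_z(\chi\Pi_2)$. We use \eqref{eq:W} and \eqref{eq:cons} and average in $X$:
\begin{align*}
\p_\mp\big(V^{\pm,2}+\nabla_L\cdot(\chi V^\pm)\big)_0+\p_YP_0&=-\p_z(V^{\mp,3}W^{\pm,2})_0,\\
\p_\mp V_0^{\pm,3}+\p_zP_0&=-\p_z(V^{\mp,3}W^{\pm,3}-\chi\Pi_2)_0-\p_Y(\chi\Pi_3)_0 .
\end{align*}
Apply the Leray projection on $\R^2$ and integrate in time. Translations preserve $\dot H^{-1}$, so
\[
\|v^\pm(t)\|_{\dot H^{-1}}\les\epsilon+\sup_{t'\ge0}\|\chi V^\pm\|_{L^2}+\int_0^\infty\big(\|V^\mp W^\pm\|_{L^2}+\|\chi\Pi\|_{L^2}\big)dt'\les\epsilon ,
\]
since the integrand is $O(\epsilon^2g(t'))$ by \eqref{eq:pointwise}. The Jacobian $J$ is comparable to one, and therefore $\|(u,b)(t)\|_{L^2}\les\epsilon$.

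\subsection{Scattering and growth of gradients}
By \eqref{eq:W} and Lemma~\ref{lem:product},
\begin{equation}\label{eq:Wfree}
\p_\mp W^\pm=-\Pi+\mathcal R^\pm,\qquad\|\Pi\|_{E_+E_-}\les\epsilon,\qquad\|\mathcal R^\pm\|_{E_+E_-}\les\epsilon^2 .
\end{equation}
So $|\p^\beta\p_\mp W^\pm|\les_\beta\epsilon g(t)$. Integrating along the characteristics of $\p_\mp$ gives \eqref{eq:scatter}. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Take $\chi_\ini=0$. Since $\p_z\Pi_1=\p_X\Pi_3$, equation \eqref{eq:Wfree} gives
\[
\p_X(\p_zW_\infty^{+,1}-\p_XW_\infty^{+,3})=\epsilon\,\p_X(\p_zu_*^1-\p_Xu_*^3)+O(\epsilon^2).
\]
For small $\epsilon$ it follows that $\p_XW^+_\infty\neq0$ at some point $(X_*,Y_*,z_*)$. Evaluate $\p_y=J^{-1}(\p_Y-t\p_X)$ at $(X_*-\alpha\sigma t,Y_*,z_*-\alpha t)$. By \eqref{eq:scatter}, $\liminf t^{-1}|\p_yW^+|>0$ there. At the same points, $\p_yW^-=O(\jap t^{-\delta})$ and $\p_y\chi=G_2/J$ is bounded. The claim follows from \eqref{eq:ub}.
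\end{proof}

\section{The condition on the field lines}
We prove Theorem~\ref{thm:dichotomy}. Constants may now depend on $\sigma$, and $x$ is lifted to $\R$. If $|b|\le\alpha/2$, the lines of $b_s+b$ can be parametrized by
\begin{equation}\label{eq:lines}
\frac d{d\tau}(x-\sigma z)=\frac{b^1-\sigma b^3}{\alpha+b^3},\qquad\frac{dy}{d\tau}=\frac{b^2}{\alpha+b^3},\qquad\frac{dz}{d\tau}=1,\qquad\tau\in\R .
\end{equation}

\subsection{Lines that return to their height}
Solve \eqref{eq:lines} for $b=b_\ini$ and real $\tau$, starting from a point of $S_{r/2}$. By the decay of $b_\ini$ in $\operatorname{Re}z$, the quantities $x-\sigma z$ and $y$ have total variation $O(\epsilon)$. So the solution stays in $S_r$. The limits $y_\pm$ of $y$ as $\tau\to\pm\infty$ are attained locally uniformly in the starting point $(x,y,z)$. They are therefore holomorphic on $S_{r/2}$. They are also periodic in $x$, and
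\[
|y_\pm-y|\les\epsilon\jap{\operatorname{Re}y}^{-2}\jap{\operatorname{Re}z}^{-1-\delta}\qquad\text{when }\pm\operatorname{Re}z\ge0 .
\]
In case (a), $y_+=y_-$ at real points and hence on all of $S_{r/2}$. Call this function $\Psi$. It is constant on field lines and obeys the last bound for both signs of $\operatorname{Re}z$.

Cauchy's estimate gives $|\p_y\Psi-1|\les\epsilon$ on $S_{r/3}$. By the contraction principle, the equation $\Psi(X,Y+\chi_\ini,z)=Y$ has a unique small solution $\chi_\ini$ on $S_{r/4}$. It is holomorphic, periodic in $X$, and real at real points. The field $b_s+b_\ini$ is tangent to the corresponding graphs, and on $S_{r/4}$
\[
|\chi_\ini|+|U_\ini|+|B_\ini|\les\epsilon\jap{\operatorname{Re}Y}^{-2}\jap{\operatorname{Re}z}^{-1-\delta}.
\]
Shifting contours in $X,Y$ and using Cauchy's estimate in $z$ gives $\|(U_\ini,B_\ini,\chi_\ini)\|_{r/8,\lambda_0}\les_{\lambda_0}\epsilon$ for every $\lambda_0$. Theorem~\ref{thm:main}, with $r/8$ in place of $r$, proves (a).

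\subsection{Lines that do not return}
Take an initial line with $y_+\ne y_-$. Let $x_\pm$ be the limits of $x-\sigma z$ at its two ends, so that $|x_+-x_-|\les\epsilon$. The velocity $\tilde u$ is $C^1$ with bounded gradient on $[0,t]$. By the induction equation, its flow carries this line to a line of $\tilde b(t)$.

Since $u\in C([0,t];H^3)$, it is bounded and tends to zero uniformly as $|z|\to\infty$. The flow at time $t$ therefore sends $(x,y,z)$ to $(x+ty,y,z)+o(1)$ as $|z|\to\infty$. So on the transported line, $x-\sigma z$ has the limits $x_\pm+ty_\pm$. Integrating the first equation in \eqref{eq:lines} at time $t$, we obtain
\[
t|y_+-y_-|-|x_+-x_-|\le\frac{2(1+|\sigma|)}\alpha\,\|b(t)\|_{L^1_zL^\infty_{x,y}} .
\]
This proves (b). \qed

\begin{thebibliography}{99}\small
\bibitem{Ali} S.~Alinhac, The null condition for quasilinear wave equations in two space dimensions I, \emph{Invent. Math.} 145 (2001).
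\bibitem{BSS} C.~Bardos, C.~Sulem and P.-L.~Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, \emph{Trans. Amer. Math. Soc.} 305 (1988).
\bibitem{BGMS} J.~Bedrossian, P.~Germain and N.~Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, \emph{Ann. of Math.} 185 (2017).
\bibitem{BGMG} J.~Bedrossian, P.~Germain and N.~Masmoudi, Dynamics near the subcritical transition of the 3D Couette flow I: Below threshold case, \emph{Mem. Amer. Math. Soc.} 266 (2020).
\bibitem{BM} J.~Bedrossian and N.~Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, \emph{Publ. Math. IH\'ES} 122 (2015).
\bibitem{Bre} Y.~Brenier, Homogeneous hydrostatic flows with convex velocity profiles, \emph{Nonlinearity} 12 (1999).
\bibitem{CL} Y.~Cai and Z.~Lei, Global well-posedness of the incompressible magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 228 (2018).
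\bibitem{DM} Y.~Deng and N.~Masmoudi, Long-time instability of the Couette flow in low Gevrey spaces, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{EP} T.~Ellingsen and E.~Palm, Stability of linear flow, \emph{Phys. Fluids} 18 (1975).
\bibitem{FR} E.~Frieman and M.~Rotenberg, On hydromagnetic stability of stationary equilibria, \emph{Rev. Mod. Phys.} 32 (1960).
\bibitem{GPW} Y.~Guo, B.~Pausader and K.~Widmayer, Global axisymmetric Euler flows with rotation, \emph{Invent. Math.} 231 (2023).
\bibitem{HXY} L.-B.~He, L.~Xu and P.~Yu, On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves, \emph{Ann. PDE} 4 (2018).
\bibitem{IJ1} A.~D.~Ionescu and H.~Jia, Inviscid damping near the Couette flow in a channel, \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{IJ2} A.~D.~Ionescu and H.~Jia, Nonlinear inviscid damping near monotonic shear flows, \emph{Acta Math.} 230 (2023).
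\bibitem{Kn1} N.~Knobel, Sobolev stability for the 2D MHD equations in the non-resistive limit, arXiv:2401.12548.
\bibitem{Kn2} N.~Knobel, Ideal magnetohydrodynamics around Couette flow: long time stability and vorticity-current instability, arXiv:2410.21835.
\bibitem{Kn3} N.~Knobel, Transition and stability of 3D MHD around Couette flow, arXiv:2511.14609.
\bibitem{Liss} K.~Liss, On the Sobolev stability threshold of 3D Couette flow in a uniform magnetic field, \emph{Comm. Math. Phys.} 377 (2020). Numbering refers to arXiv:1812.11540.
\bibitem{MZ} N.~Masmoudi and W.~Zhao, Nonlinear inviscid damping for a class of monotone shear flows in a finite channel, \emph{Ann. of Math.} 199 (2024).
\bibitem{RZZ} Y.~Rao, Z.~Zhang and R.~Zi, Stability threshold of Couette flow for the 3D MHD equations, \emph{J. Funct. Anal.} (2025).
\bibitem{WXZ} F.~Wang, L.~Xu and Z.~Zhang, The stability threshold for 3D MHD equations around Couette with rationally aligned magnetic field, arXiv:2505.19822.
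\bibitem{WZ17} D.~Wei and Z.~Zhang, Global well-posedness of the MHD equations in a homogeneous magnetic field, \emph{Anal. PDE} 10 (2017).
\bibitem{WZ21} D.~Wei and Z.~Zhang, Transition threshold for the 3D Couette flow in Sobolev space, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{Zak} V.~E.~Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, \emph{Funct. Anal. Appl.} 14 (1980).
\bibitem{ZZ} W.~Zhao and R.~Zi, Asymptotic stability of Couette flow in a strong uniform magnetic field for the Euler-MHD system, arXiv:2305.04052.
\end{thebibliography}

\end{document}
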